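\documentclass[reqno,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\Df}{\mathcal D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\restr}[1]{|_{#1}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Test}{Test}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Optimal bounds for the reference measure\\ of $\RCD$ spaces under charts}
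\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reference measure of an $\RCD(K,N)$ space of essential dimension $n$ is known to be absolutely continuous in charts. We prove that its density $\theta$ is locally bounded, and for all $2\le n<N$ we find the largest $p$ for which $1/\theta$ is always locally in weak $L^p$.

We also show that the reference measure and $\Hn$ have the same null sets when $N<n(n+3)/(n-1)$, and that the Hausdorff dimension never exceeds the larger of $n$ and $\frac12\big(n-1+\sqrt{(n-1)(N-1)}\big)$. Both statements are optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

We study how far the reference measure of a finite dimensional $\RCD$ space can be from the Lebesgue measure when it is read in a chart. The charts were built by Mondino--Naber \cite{MN}, and Bru\`e--Semola \cite{BS} proved that they all have the same dimension $n\le N$, called the essential dimension. The theorem we strengthen is due to Gigli--Pasqualetto \cite{GP} and, independently, to Kell--Mondino \cite{KM} (see also \cite{DPMR}):
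\begin{quote}
If $(U,\varphi)$ is a Mondino--Naber chart of an $\RCD(K,N)$ space $(X,\sfd,\mm)$, then $\varphi_*(\mm\restr U)\ll\mathcal L^n$.
\end{quote}
Equivalently, $\mm=\theta\Hn$ on a set of full measure. The theorem gives no information on the size of $\theta$. If $n=N$ then $\theta$ is constant \cite{BGHZ}, and if $n=1$ the space is an explicit weighted interval or circle \cite{KL}, so we assume $2\le n<N$. In this range the strongest general bound we know of is the recent one by Ren \cite{Ren}, namely $\log\theta\in L^2_{loc}(\mm)$.

Put $\kappa:=N-n$ and
\begin{equation}\label{eq:p}
p_0:=\frac2{n-1}\bigg(\sqrt{\frac{n(N-1)}{\kappa}}-1\bigg),\qquad
p:=\begin{cases}1+1/\kappa&\text{if }\kappa\le1,\\ p_0&\text{if }\kappa\ge1.\end{cases}
\end{equation}
Informally, our main result is:
\begin{quote}
The density $\theta$ is locally bounded, and on every bounded set $\mm(\{\theta<\lambda\})\le C\lambda^p$. The same holds for the density of $\varphi_*(\mm\restr U)$ in any biLipschitz chart. For no value of $n$ and $N$ can $p$ be increased.
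\end{quote}
The precise statements are Theorem \ref{thm:main}, Corollary \ref{cor:charts} and Proposition \ref{prop:sharp}.

\bigskip

The estimates behind this result also decide when the converse relation $\Hn\ll\mm$ holds. Cheeger--Colding \cite{CC} asked whether the singular set of a collapsed Ricci limit can have larger Hausdorff dimension than the regular set; see also \cite[Open Problem 3.2]{Na}. Pan--Wei \cite{PW} showed that it can, and their examples were used in \cite{DHPW} to produce anomalous Weyl laws. Put
\begin{equation}\label{eq:D}
N_*:=\frac{n(n+3)}{n-1},\qquad D=D(n,N):=\frac{n-1+\sqrt{(n-1)(N-1)}}2.
\end{equation}
A computation shows that $p>1$, $D<n$ and $N<N_*$ are equivalent conditions. In Theorem \ref{thm:cov} we prove:
\begin{quote}
One always has $\dim_{\mathcal H}X\le\max\{n,D\}$. If $N<N_*$, then $\Hn$ is locally finite and equal to $\theta^{-1}\mm$ on the whole of $X$, and the classical Weyl law holds when $X$ is compact.
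\end{quote}
The dimension bound is attained for all $n,N$, and for every $N\ge N_*$ there is a space on which $\Hn$ is neither locally finite nor absolutely continuous w.r.t.\ $\mm$. Since $N_*\ge9$ and $N_*>n+4$, the Hausdorff and essential dimensions coincide whenever $N\le9$ or $N-n\le4$. The general upper bounds previously available \cite{CC,DPG} are of order $N$, while $D$ is of order $\sqrt{nN}$.

Optimality is meant within the $\RCD$ class. For $n=2$ and integer $N\ge10$, the Ricci limits of Pan--Wei already have dimension $D$, as one sees from the parameters in \cite[Section 3]{DHPW}.

\bigskip

The proof goes as follows.
\begin{itemize}
\item[i)] We approximate $\log\theta$ using the diagonal of the heat kernel. The derivatives of the approximations along $\nabla u$ converge to $\Delta u-\tr\Hess u$.
\item[ii)] We apply Han's Bochner inequality \cite{Han} to the heat flow of a distance function. This shows that $\log\theta$ is a Sobolev function on almost every geodesic issuing from a given point, and that it satisfies there the Riccati inequality of weighted manifolds, with the exact constants $n-1$ and $N-n$.
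\item[iii)] This inequality bounds $\theta$ near the ends of a geodesic in terms of its value at the midpoint. Averaging over the base point gives the main theorem.
\item[iv)] The same bounds count the balls which are not collapsed at their own scale. The other balls are close to spaces of lower essential dimension, and are handled by induction on $n$.
\end{itemize}
Section \ref{se:tools} contains i), ii) and the one dimensional estimates. The main results are proved in Section \ref{se:main}.

\bigskip

Several ingredients have precedents. That $\Delta u-\tr\Hess u$ is the derivative of $\log\theta$ along $\nabla u$ was proved in distributional form by Ren \cite{Ren}, using Green functions; related results are in \cite{BGHZ,BG}. We need a kernel estimate as well, so we give a separate proof, based on a commutator computation in the style of Ambrosio--Trevisan \cite{AT}. Our upper bound on $\theta$ is closely related to Ren's corrected entropy, whose monotonicity gives an estimate of the same form on smooth spaces. It also recovers his theorem that there are no regular points of dimension less than $n$. Regularising distance functions by the heat flow to get Hessian bounds along geodesics goes back to Colding--Naber \cite{CN} and Deng \cite{De}. The examples of Section \ref{se:sharp} are higher dimensional versions of those in \cite{PW,DHPW}. Lower bounds on $N$ in a similar spirit to ours, for certain blow-downs of manifolds with non-negative Ricci curvature, appear in \cite{NPZ}.

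\section{Technical tools}\label{se:tools}

\subsection{Setting and known facts}

From now on $(X,\sfd,\mm)$ is an $\RCD(-1,N)$ space with full support and essential dimension $n$, where $2\le n<N<\infty$. Any $K$ reduces to this case by scaling. The class is preserved when the distance is magnified or the measure is multiplied by a constant. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n,N$, and $a\approx b$ means $ca\le b\le Ca$. We use the calculus of \cite{Gi18}, the Bishop--Gromov inequality $\mm(B_R(x))\le C(R/r)^N\mm(B_r(x))$ for $r\le R\le10$, and the following facts.

\medskip\noindent{\bf Density} \cite{MN,GP,KM,BS,AHT}. The module $L^2(TX)$ has dimension $n$. There is a Borel set $\mathcal R^*$ of full measure on which
\[
\theta(x):=\lim_{r\downarrow0}\frac{\mm(B_r(x))}{\omega_nr^n}
\]
exists in $(0,\infty)$, and $\mm=\theta\Hn\restr{\mathcal R^*}$. We put $\theta:=1$ outside $\mathcal R^*$ and $\ell:=\log\theta$.

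\medskip\noindent{\bf Heat flow} \cite{JLZ,Da,AHT}. Let $P_t$ be the heat flow and $k_t^x(y)=k_t^y(x)$ its kernel. For $t\le10$,
\begin{equation}\label{eq:gauss}
\frac{c\,e^{-\sfd^2(x,\cdot)/3t}}{\mm(B_{\sqrt t}(x))}\le k^x_t,\qquad
k^x_t+\sqrt t\,|\nabla k^x_t|+t|\Delta k^x_t|\le\frac{C\,e^{-\sfd^2(x,\cdot)/5t}}{\mm(B_{\sqrt t}(x))}.
\end{equation}
In particular $k_s^x\le Ck_t^x$ if $2s\le t\le7s$. Moreover $(4\pi t)^{n/2}k_t^x(x)\to1/\theta(x)$ for a.e.\ $x$ as $t\downarrow0$. The Bakry--\'Emery estimate $|\nabla P_tf|^2\le e^{2t}P_t|\nabla f|^2$ holds.

\medskip\noindent{\bf Bochner inequality} \cite{Sa,Gi18,Han}. Let $\Test$ be the algebra of bounded Lipschitz functions $u\in D(\Delta)$ with $\Delta u\in W^{1,2}\cap L^\infty$. It contains $k_t^x$ and $P_t(L^2\cap L^\infty)$, and its gradients generate $L^2(TX)$. For $u\in\Test$ put
\[
\Df u:=\Delta u-\tr\Hess u,\qquad G(u):=|\Hess u|^2+\frac{(\Df u)^2}\kappa .
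\]
Then $|\nabla u|^2\in W^{1,2}$, and for every non-negative $\phi\in W^{1,2}\cap L^\infty$
\begin{equation}\label{eq:han}
-\int\tfrac12\la\nabla\phi,\nabla|\nabla u|^2\ra+\phi\la\nabla u,\nabla\Delta u\ra\,\d\mm\ge\int\phi\big(G(u)-|\nabla u|^2\big)\,\d\mm .
\end{equation}

\medskip\noindent{\bf Rays} \cite{Gi15,CM,De}. Fix $x\in X$ and let $\sfd_x:=\sfd(x,\cdot)$, so that $|\nabla\sfd_x|=1$ a.e. Up to a null set, $X$ is the disjoint union of rays $\gamma_\alpha((0,L_\alpha))$. Here $\gamma_\alpha$ is a maximal minimizing geodesic of unit speed starting at $x$, and $L_\alpha\in(0,\infty]$. Since geodesics do not branch, each point of a ray is joined to $x$ by only one geodesic. One has
\[
\mm=\int(\gamma_\alpha)_*(h_\alpha\mathcal L^1)\,\d\qq(\alpha),
\]
where $H_\alpha:=\log h_\alpha$ is locally Lipschitz on $(0,L_\alpha)$ and satisfies $H_\alpha''+(H_\alpha')^2/(N-1)\le1$ in the sense of distributions. For Lipschitz $\phi$ one has $(\phi\circ\gamma_\alpha)'=\la\nabla\phi,\nabla\sfd_x\ra\circ\gamma_\alpha$ a.e. The Laplacian of $\sfd_x$ in $X\setminus\{x\}$ is a Radon measure. Its absolutely continuous part has density $H'$, the function on $X$ equal to $H_\alpha'(t)$ at $\gamma_\alpha(t)$.

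\subsection{The gradient of the logarithm of the density}

For $t\le1$ put
\[
Z_t(x):=k_{2t}^x(x)=\int(k_t^x)^2\,\d\mm,\qquad\ell_t:=-\log\big((8\pi t)^{n/2}Z_t\big),\qquad M_t\phi:=\int_0^t\frac{P_{2s}\phi}{2\sqrt{st}}\,\d s.
\]
Then $\ell_t\to\ell$ a.e., and $M_t$ is a symmetric Markov operator.

\begin{proposition}\label{prop:W}
The function $\ell_t$ is $C/\sqrt t$-Lipschitz, and
\begin{equation}\label{eq:kernel}
\la\nabla u,\nabla\ell_t\ra^2\le C\,M_t(G(u))\qquad\mm\text{-a.e.},\quad\forall u\in\Test.
\end{equation}
As $t\downarrow0$, $\nabla\ell_t$ converges locally in measure to a measurable vector field $W$, and $\Df u=\la W,\nabla u\ra$ for every $u\in\Test$.
\end{proposition}
\begin{proof}
We have $\nabla Z_t(x)=2\int k_t^x(y)\nabla k_t^y(x)\,\d\mm(y)$, so the Lipschitz bound follows from \eqref{eq:gauss}.

\smallskip\noindent{\bf Step 1: A representation formula.} Fix $u\in\Test$ and write $Vf:=\la\nabla u,\nabla f\ra$. By the definition of the Hessian, for $f,g\in\Test$
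\[
\int\Delta f\,Vg+\Delta g\,Vf\,\d\mm=\int-2\Hess u(\nabla f,\nabla g)+\Delta u\la\nabla f,\nabla g\ra\,\d\mm .
\]
Write $k_s:=k_s^x$ and let $a(s):=\int k_sVk_{2t-s}\,\d\mm$ for $0<s\le t$. Then $a(t)=-\frac12\int\Delta u\,k_t^2\,\d\mm$. The heat equation and the identity above give
\[
a'(s)=\int-2\Hess u(\nabla k_s,\nabla k_{2t-s})+\Delta u\,\dv(k_s\nabla k_{2t-s})\,\d\mm .
\]
For $s<t$ the semigroup law gives $a(s)=\int k_t^x(y)\,P_s(Vk^y_{t-s})(x)\,\d\mm(y)$. As a function of $x$, this converges in $L^1_{loc}$ to $\frac12VZ_t$ as $s\downarrow0$. Integrating $a'$ and dividing by $Z_t$ we obtain
\begin{equation}\label{eq:rep}
\la\nabla u,\nabla\ell_t\ra=\mathcal S_t(\Delta u)-\mathcal T_t(\Hess u)\qquad\mm\text{-a.e.},
\end{equation}
where, for a function $\phi$ and a symmetric tensor $A$,
\begin{align*}
\mathcal S_t\phi(x)&:=\frac1{Z_t(x)}\Big(\int\phi\,k_t^2\,\d\mm+2\int_0^t\!\!\int\phi\,\dv(k_s\nabla k_{2t-s})\,\d\mm\,\d s\Big),\\
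\mathcal T_tA(x)&:=\frac4{Z_t(x)}\int_0^t\!\!\int A(\nabla k_s,\nabla k_{2t-s})\,\d\mm\,\d s.
\end{align*}
For $s\le t$, \eqref{eq:gauss} gives
\[
k_t+\sqrt t|\nabla k_{2t-s}|+t|\Delta k_{2t-s}|\le CZ_t(x),\qquad(\sqrt s+\sfd_x)\big(|\nabla k_s|+k_s/\sqrt s\big)\le Ck_{2s},
\]
and also $k_t\le Ck_{2s}$ if $s\ge5t/6$. Hence $|\mathcal S_t\phi|\le CM_t|\phi|$ and $|\mathcal T_tA|\le CM_t|A|$. This justifies the integration of $a'$ and shows that both operators are uniformly bounded on $L^2$. Since $|\Hess u|^2+|\Delta u|^2\le CG(u)$, it also proves \eqref{eq:kernel}.

\smallskip\noindent{\bf Step 2: The limit.} Notice that $\mathcal S_t1=1$. For bounded Lipschitz $\phi$ the same kernel bounds give
\begin{equation}\label{eq:comm}
|\mathcal S_t\phi-\phi|\le C\sqrt t\Lip(\phi),\qquad|\mathcal T_t(\phi A)-\phi\mathcal T_tA|\le C\sqrt t\Lip(\phi)M_t|A|.
\end{equation}
By density, $\mathcal S_t\phi\to\phi$ in $L^2_{loc}$ for every $\phi\in L^2$. For $f,g\in\Test$, write \eqref{eq:rep} for $u=fg$, then subtract $f$ times \eqref{eq:rep} for $g$ and $g$ times \eqref{eq:rep} for $f$. The left hand sides cancel. The Leibniz rules for $\Delta$ and $\Hess$, together with \eqref{eq:comm}, then yield
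\[
\mathcal T_t(\d f\otimes\d g+\d g\otimes\d f)\to2\la\nabla f,\nabla g\ra\qquad\text{in }L^2_{loc}.
\]
Combinations of such tensors with bounded Lipschitz coefficients are dense among symmetric $L^2$ tensors. So, using \eqref{eq:comm} again, $\mathcal T_tA\to\tr A$ in $L^2_{loc}$ for all of them. Therefore $\la\nabla u,\nabla\ell_t\ra\to\Df u$ in $L^2_{loc}$. Almost all of $X$ is covered by countably many Borel sets, on each of which $n$ gradients of test functions form a basis, and the conclusion follows.
\end{proof}

\subsection{A Riccati inequality along rays}

\begin{theorem}\label{thm:ric}
Fix any $x\in X$. For $\qq$-a.e.\ $\alpha$, the function $\ell\circ\gamma_\alpha$ coincides a.e.\ with some $\ell_\alpha\in W^{1,2}_{loc}(0,L_\alpha)$, and in the sense of distributions
\begin{equation}\label{eq:ric}
H_\alpha''+\frac{(H_\alpha'-\ell_\alpha')^2}{n-1}+\frac{(\ell_\alpha')^2}{\kappa}\le1 .
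\end{equation}
\end{theorem}
\begin{proof}
{\bf Set up.} Fix $0<t_1<t_2<t_3$, a non-negative $\psi\in C_c^\infty(t_1,t_2)$ and a measurable set $A$ of indices with $L_\alpha>t_3$. Define $\eta,\eta^*$ on $X$ by
\[
\eta(\gamma_\alpha(t)):=\mathbf 1_A(\alpha)\psi(t),\qquad\eta^*(\gamma_\alpha(t)):=\mathbf 1_A(\alpha)(\psi h_\alpha)'(t)/h_\alpha(t).
\]
In this proof constants may depend on these data. By Riccati comparison $H_\alpha'$ is bounded on $(t_1,t_2)$, uniformly in $\alpha\in A$. Thus $\eta^*$ is bounded, and integrating by parts on each ray gives
\begin{equation}\label{eq:ibp}
\int\eta\la\nabla\phi,\nabla\sfd_x\ra\,\d\mm=-\int\phi\,\eta^*\,\d\mm\qquad\text{for every Lipschitz }\phi.
\end{equation}
Choose $\chi\in C_c^\infty(0,\infty)$ with $|\chi'|\le1$ and $\chi'=1$ on $[t_1,t_2]$. Put $f:=\chi\circ\sfd_x$, $u_s:=P_sf$ and $w:=\la W,\nabla\sfd_x\ra$.

\smallskip\noindent{\bf Step 1: The heat flow of the distance.} The Laplacian of $f$ is a finite measure. By \eqref{eq:gauss} and the differentiation theorem for measures, $\Delta u_s\to H'$ a.e.\ on $\{t_1<\sfd_x<t_2\}$. Hence $(u_\tau-f)/\tau\to H'$ a.e.\ there as well.

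We claim that $|u_\tau-f|(y)\le C\tau$ for $\tau\le1$ and $y=\gamma_\alpha(t)$ with $\alpha\in A$, $t\in(t_1,t_2)$. Laplacian comparison \cite{Gi15} gives $P_\tau(\sfd_o^2)(y)\le\sfd_o^2(y)+C\tau$ whenever $\sfd(o,y)\le t_3$. By Jensen's inequality, for $o\neq y$ this implies $P_\tau\sfd_o(y)\le\sfd_o(y)+C\tau/\sfd_o(y)$. We use this with $o=x$, and with $o=\gamma_\alpha(t_3)$, for which $\sfd_x\ge t_3-\sfd_o$ with equality at $y$. The result is $|P_\tau\sfd_x-\sfd_x|(y)\le C\tau$. The claim follows, because $|f-f(y)-\sfd_x+\sfd_x(y)|\le C\sfd_y^2$.

Put $E(\tau):=\int\eta(1-\la\nabla u_\tau,\nabla f\ra)\,\d\mm$. By \eqref{eq:ibp}, $E(\tau)=\int(u_\tau-f)\eta^*\,\d\mm$, so that
\begin{equation}\label{eq:E}
|E(\tau)|\le C\tau,\qquad\lim_{\tau\downarrow0}\frac{E(\tau)}\tau=\int H'\eta^*\,\d\mm .
\end{equation}
Since $|\nabla u_\tau|\le e^\tau$ and $1-|\nabla u_\tau|^2\le2(1-\la\nabla u_\tau,\nabla f\ra)$, we also get
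\begin{equation}\label{eq:close}
\int\eta|\nabla u_\tau-\nabla\sfd_x|^2\,\d\mm\le C\tau,\qquad\int\eta\big(e^{2\tau}-|\nabla u_\tau|^2\big)\,\d\mm\le C\tau .
\end{equation}

\smallskip\noindent{\bf Step 2: The inequality, with $w$ in place of $\ell_\alpha'$.} Fix an integer $m\ge1$. Put $g_s:=|\nabla u_s|^2$, $\eta_s:=P_{\tau-s}\eta$ and $I(s):=\frac1m\int\eta_sg_s^m\,\d\mm$. Differentiate $I$ and apply \eqref{eq:han} with $\phi=\eta_sg_s^{m-1}$. This gives
\[
I'\le-2\int\eta_sF_s\,\d\mm+2mI,\qquad F_s:=g_s^{m-1}G(u_s)+2(m-1)g_s^{m-2}|\Hess u_s(\nabla u_s,\cdot)|^2,
\]
where the last term is absent if $m=1$. We have $mI(s)\le e^{2ms}\|\eta\|_{L^1}$, and by convexity
\[
(1-g_\tau^m)/m\le2(1-|\nabla u_\tau|)\le2(1-\la\nabla u_\tau,\nabla f\ra).
\]
Integrating in $s$ we obtain
\begin{equation}\label{eq:F}
\frac1\tau\int_0^\tau\!\!\int\eta_sF_s\,\d\mm\,\d s\le\frac{E(\tau)}\tau+e^{2m\tau}\|\eta\|_{L^1}.
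\end{equation}
For a symmetric $n\times n$ matrix $S$ and a unit vector $\nu$,
\[
|S|^2+2(m-1)|S\nu|^2\ge(2m-1)S_{\nu\nu}^2+\frac{(\tr S-S_{\nu\nu})^2}{n-1}\ge\frac{(\tr S)^2}{n_m},\qquad n_m:=n-1+\frac1{2m-1}.
\]
Therefore $F_s\ge g_s^{m-1}\big((\Delta u_s-\Df u_s)^2/n_m+(\Df u_s)^2/\kappa\big)$.

As $\tau\downarrow0$ with $s/\tau$ fixed, we have $\eta_s\to\eta$, $g_s\to1$, $\Delta u_s\to H'$ and $\Df u_s=\la W,\nabla u_s\ra\to w$ in measure on $\{\eta>0\}$. Apply Fatou's lemma in \eqref{eq:F}, use \eqref{eq:E}, and then let $m\to\infty$:
\[
\int\eta\Big(\frac{(H'-w)^2}{n-1}+\frac{w^2}\kappa\Big)\d\mm\le\int H'\eta^*+\eta\,\d\mm .
\]
The set $A$ is arbitrary, and $t_1,t_2,t_3,\psi$ can be taken in countable dense families. So for a.e.\ $\alpha$ the function $w_\alpha:=w\circ\gamma_\alpha$ is in $L^2_{loc}$, and \eqref{eq:ric} holds with $w_\alpha$ in place of $\ell_\alpha'$.

\smallskip\noindent{\bf Step 3: $w$ is the derivative of $\ell$.} Take $\tau=7t$ and $m=1$ in \eqref{eq:F}. We find $\sigma=\sigma(t)\in(0,t)$ with $\int G(u_\sigma)P_{7t-\sigma}\eta\,\d\mm\le C$. By \eqref{eq:gauss}, $M_tP_t\eta\le CP_{7t-\sigma}\eta$, so \eqref{eq:kernel} gives
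\begin{equation}\label{eq:ui}
\int P_t\eta\,\la\nabla u_\sigma,\nabla\ell_t\ra^2\,\d\mm\le C.
\end{equation}
Let $v_t:=\zeta\arctan\ell_t$, where $\zeta$ is Lipschitz with compact support and equal to $1$ on $B_{t_3}(x)$. By Proposition \ref{prop:W}, $\sqrt t|\nabla v_t|$ is uniformly bounded and tends to $0$ in measure. Hence $t\int|\nabla v_t|^2\,\d\mm\to0$.

The symmetric bilinear form
\[
Q(\phi_1,\phi_2):=e^{2t}\int P_t\eta\,\la\nabla\phi_1,\nabla\phi_2\ra\,\d\mm-\int\eta\la\nabla P_t\phi_1,\nabla P_t\phi_2\ra\,\d\mm
\]
is non-negative by the Bakry--\'Emery estimate. We have $Q(u_\sigma,u_\sigma)\le Ct$ by \eqref{eq:close}, and $Q(v_t,v_t)=o(1/t)$. Thus $Q(u_\sigma,v_t)\to0$. In the same way \eqref{eq:close} gives $\int\eta\la\nabla u_{\sigma+t}-\nabla\sfd_x,\nabla P_tv_t\ra\,\d\mm\to0$. Together with \eqref{eq:ibp}, these two limits show that
\[
-\int\eta^*P_tv_t\,\d\mm=e^{2t}\int P_t\eta\,\la\nabla u_\sigma,\nabla v_t\ra\,\d\mm+o(1).
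\]
The integrand on the right is supported in a fixed compact set, is bounded in $L^2$ by \eqref{eq:ui}, and converges in measure to $\eta w/(1+\ell^2)$. Also $P_tv_t\to\zeta\arctan\ell$ in $L^2$. We conclude that
\[
-\int\eta^*\arctan\ell\,\d\mm=\int\frac{\eta\,w}{1+\ell^2}\,\d\mm .
\]

\smallskip\noindent{\bf Conclusion.} Localising as in Step 2, for a.e.\ $\alpha$ the function $\arctan\ell\circ\gamma_\alpha$ has a representative $b\in W^{1,2}_{loc}$ with $b'=w_\alpha\cos^2b$. On the non-empty open set $\{|b|<\pi/2\}$ we have $(\tan b)'=w_\alpha$. As $w_\alpha\in L^1_{loc}(0,L_\alpha)$, this set has no boundary point in $(0,L_\alpha)$. So $\ell_\alpha:=\tan b$ has the required properties.
\end{proof}

\subsection{Estimates on a single ray}

For $q>0$ put
\[
e(q):=\tfrac12\Big(\sqrt{(N-1)\big(n-1+\kappa(q-1)^2\big)}-(N-1)+\kappa q\Big).
\]
This is the positive root of $e^2+(N-1-\kappa q)e=(n-1)\kappa q^2/4$. The number $p_0$ solves
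\begin{equation}\label{eq:p0}
(n-1)\kappa p_0^2+4\kappa p_0=4N,
\end{equation}
and therefore
\begin{equation}\label{eq:e}
e(p_0)=1,\qquad e(2)=\kappa,\qquad e(1)=D-n+1 .
\end{equation}
By \eqref{eq:p0}, $p_0\le2$ if and only if $\kappa\ge1$.

\begin{lemma}\label{le:1d}
Let $H$ be locally Lipschitz and $\ell\in W^{1,2}_{loc}$ on $(0,T)$, where $T\le4$, and suppose they satisfy \eqref{eq:ric}. Put $h:=e^H$ and $\theta:=e^\ell$.
\begin{itemize}
\item[i)] If the length of an interval does not exceed its distance from $\{0,T\}$, then $H$ and $\ell$ oscillate on it by at most $C$. Moreover $h(t)\le Ch(t/2)$ for all $t$, and $h(s)\le Ch(t)$ for $s\le t\le T/2$.
\item[ii)] For $s\le t\le T/2$ and $q>0$,
\begin{align}
s^{n-1}\frac{\theta(s)^2}{h(s)}&\le C\,t^{n-1}\frac{\theta(t)^2}{h(t)},\label{eq:up}\\
\frac{h(s)}{\theta(s)^q}&\le C(n,N,q)\Big(\frac ts\Big)^{e(q)}\frac{h(t)}{\theta(t)^q}.\label{eq:low}
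\end{align}
\end{itemize}
The same statements hold after the reflection $t\mapsto T-t$.
\end{lemma}
\begin{proof}
Inequality \eqref{eq:ric} is invariant under reflection. It implies $H''+(H')^2/(N-1)\le1$, whence $-C/(T-t)\le H'(t)\le C/t$. This proves the claims about $H$ in i). On an interval $J$ as in i), integrating \eqref{eq:ric} gives $\int_J(\ell')^2\le C/|J|$, which bounds the oscillation of $\ell$.

Let $j:=H-\ell$ and $\xi,\zeta\in\R$. At a point $r\in(s,t)$ we have
\[
\frac{(j')^2}{n-1}\ge\frac{2\xi j'}r-\frac{(n-1)\xi^2}{r^2},\qquad\frac{(\ell')^2}\kappa\ge\frac{2\zeta\ell'}r-\frac{\kappa\zeta^2}{r^2}.
\]
Insert these in \eqref{eq:ric}, multiply by $r$ and integrate over $(s,t)$. Since $|rH'(r)|\le C$ there,
\[
(2\xi-1)\big(j(t)-j(s)\big)+(2\zeta-1)\big(\ell(t)-\ell(s)\big)\le\big((n-1)\xi^2+\kappa\zeta^2\big)\log\frac ts+C.
\]
The choice $\xi=1$, $\zeta=0$ gives \eqref{eq:up}. For \eqref{eq:low} take $\mu>0$, $2\xi=1-\mu$ and $2\zeta=1-(1-q)\mu$. The left hand side becomes $\mu\big((H-q\ell)(s)-(H-q\ell)(t)\big)$, and
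\[
\frac{(n-1)\xi^2+\kappa\zeta^2}\mu=\frac14\Big(\frac{N-1}\mu+\mu\big(n-1+\kappa(q-1)^2\big)\Big)-\frac{N-1-\kappa q}2 .
\]
The minimum of this expression over $\mu>0$ is $e(q)$.
\end{proof}

For a ball $B=B_R(\bar x)$ put $\Theta_B:=\mm(B)/R^n$. Let $\theta_B$ be a median of $\theta$ on $B$, so that each of the sets $B\cap\{\theta\ge\theta_B\}$ and $B\cap\{\theta\le\theta_B\}$ has at least half the measure of $B$. The quantities $\theta$, $\theta_B$, $\Theta_B$ scale in the same way. We may therefore assume in proofs that $B$ is \emph{normalised}, meaning $R=1$ and $\mm(B)=1$.

Let $B$ be normalised and $x\in B$. Truncate the rays from $x$ at $T=T_\alpha:=\min\{L_\alpha,4\}$ and put $\theta_\alpha:=e^{\ell_\alpha}$. Almost every $y\in B$ has the form $\gamma_\alpha(t)$ with $t<\min\{T,2\}$, and we write
\[
s=s(x,y):=T-t,\qquad z=z(x,y):=\gamma_\alpha(t/2).
\]
For a.e.\ $y$ we have $\theta(y)=\theta_\alpha(t)$ and $\theta(z)=\theta_\alpha(t/2)$. The point $z$ is the unique midpoint of $x$ and $y$, so it is a symmetric Borel function of the pair, defined for a.e.\ pair. By Lemma \ref{le:1d} i),
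\begin{equation}\label{eq:mid}
\theta(z)\approx\theta(y)\ \text{ if }t\le T/2,\qquad\theta(z)\approx\theta_\alpha(T/2)\ \text{ if }t>T/2,
\end{equation}
\begin{equation}\label{eq:mass}
\int T_\alpha h_\alpha(T_\alpha/2)\,\d\qq(\alpha)\le C\mm(B_4(x))\le C.
\end{equation}

\begin{lemma}\label{le:mid}
Let $B$ be normalised and $x\in B$. Then for all $\lambda>0$
\begin{equation}\label{eq:pair}
\mm(\{y\in B:\theta(y)<\lambda\theta(z)\})\le C\lambda^{p_0}.
\end{equation}
Moreover there is $\Lambda_0=\Lambda_0(n,N)$ such that
\begin{equation}\label{eq:quarter}
\mm(\{y\in B:\theta(z)\ge\theta_B/\Lambda_0\})\ge\tfrac14,\qquad\mm(\{y\in B:\theta(z)\le\Lambda_0\theta_B\})\ge\tfrac14 .
\end{equation}
\end{lemma}
\begin{proof}
We may assume $\lambda$ small. By \eqref{eq:mid}, the points counted in \eqref{eq:pair} then have $s<T/2$ and $\theta_\alpha(T-s)<C\lambda\theta_\alpha(T/2)$. On a ray containing such points, let $s_*$ be the supremum of these values of $s$. By the reflected Lemma \ref{le:1d} with $q=p_0$, and by \eqref{eq:e}, the ray contributes at most
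\[
\int_0^{s_*}h_\alpha(T-s)\,\d s\le Cs_*h_\alpha(T-s_*)\le C\lambda^{p_0}\,Th_\alpha(T/2).
\]
Now \eqref{eq:pair} follows from \eqref{eq:mass}.

Applying Lemma \ref{le:1d} i) on dyadic intervals gives $|\ell_\alpha(T-s)-\ell_\alpha(T/2)|\le C\log(T/s)$ for $s\le T/2$. So, for large $\Lambda$, the inequality $\theta(y)>\Lambda\theta(z)$ forces $s\le C\Lambda^{-c}T$. By Lemma \ref{le:1d} i) and \eqref{eq:mass}, such points have measure at most $C\Lambda^{-c}$. Together with \eqref{eq:pair}, this shows that for $\Lambda_0$ large we have $\Lambda_0^{-1}\le\theta(z)/\theta(y)\le\Lambda_0$ outside a set of measure $1/4$. The definition of median gives \eqref{eq:quarter}.
\end{proof}

\section{Statement and proof of the main results}\label{se:main}

\subsection{Bounds on the density}

\begin{theorem}\label{thm:main}
Let $(X,\sfd,\mm)$ be an $\RCD(-1,N)$ space of essential dimension $n$, with $2\le n<N<\infty$, and let $p$ be as in \eqref{eq:p}. There is $C=C(n,N)$ such that, for every ball $B$ of radius at most $1$,
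\begin{gather}
\theta\le C\,\theta_B^2/\Theta_B\qquad\mm\text{-a.e.\ on }B,\label{eq:mainup}\\
\mm\big(B\cap\{\theta<\lambda\Theta_B\}\big)\le C\lambda^p\,\mm(B)\qquad\forall\lambda>0.\label{eq:mainlow}
\end{gather}
In particular $\theta\in L^\infty_{loc}(\mm)$, and for every bounded set $E$ there is $C_E$ such that $\mm(B_r(x))\le C_Er^n$ for all $x\in E$ and $r\le1$.
\end{theorem}
\begin{proof}
We assume that $B$ is normalised.

\smallskip\noindent{\bf Step 1: The upper bound.} For every $y$, almost every $x$ is an interior point of a ray from $y$. Along that ray $\theta$ agrees a.e.\ with a continuous function, which for a.e.\ $x$ takes the value $\theta(x)$ at $x$. So for a.e.\ pair $(x,y)$ the approximate limit of $\theta$ at $x$, along the geodesic joining $x$ to $y$, is $\theta(x)$. By Fubini's theorem, for a.e.\ $x$ the rays from $x$ satisfy $\theta_\alpha(0+)=\theta(x)$ for $\qq$-a.e.\ $\alpha$.

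Fix such a point $x\in B\cap\mathcal R^*$ and put $a_\alpha:=\liminf_{r\downarrow0}r^{1-n}h_\alpha(r)$. By Fatou's lemma,
\[
\int a_\alpha\,\d\qq\le n\lim_{r\downarrow0}r^{-n}\mm(B_r(x))=n\omega_n\theta(x).
\]
Let $y=\gamma_\alpha(t)\in B$ satisfy $\theta(z)\le\Lambda_0\theta_B$. Apply \eqref{eq:up} between $r$ and $t/2$, and let $r\downarrow0$. This gives
\[
h_\alpha(t)\le Ch_\alpha(t/2)\le C\theta_B^2\,\theta(x)^{-2}a_\alpha .
\]
Integrating over these points $y$ and using \eqref{eq:quarter}, we get $\frac14\le C\theta_B^2/\theta(x)$. This is \eqref{eq:mainup}.

Since $\theta\ge\theta_B$ on half of $B$, it follows that every ball of radius at most $1$ satisfies
\begin{equation}\label{eq:Tt}
\Theta_B\le C\theta_B .
\end{equation}
The last sentence of the theorem follows from \eqref{eq:mainup} and \eqref{eq:Tt}.

\smallskip\noindent{\bf Step 2: The exponent $p_0$.} Use \eqref{eq:quarter} with the roles of $x$ and $y$ exchanged. For every $y\in B$, the points $x\in B$ with $\theta(z)\ge\theta_B/\Lambda_0$ have measure at least $1/4$. Hence, by \eqref{eq:pair},
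\begin{equation}\label{eq:median}
\tfrac14\mm(B\cap\{\theta<\lambda\theta_B\})\le(\mm\otimes\mm)\big(\{(x,y)\in B^2:\theta(y)<\lambda\Lambda_0\theta(z)\}\big)\le C\lambda^{p_0}.
\end{equation}
Combined with \eqref{eq:Tt}, this proves \eqref{eq:mainlow} with exponent $p_0$ for all $\kappa$. In particular the theorem holds for $\kappa\ge1$.

\smallskip\noindent{\bf Step 3: The case $\kappa<1$.} Now $p_0>1$. So Step 2, applied to a ball $B'=B_{2\eps}(y)$ with $\eps\le1/2$, gives
\[
\mm(B'\cap\{\theta<\delta\eps^\kappa\})\le C\,\frac{\delta\eps^\kappa}{\Theta_{B'}}\,\mm(B')\le C\delta\eps^N\qquad\forall\delta>0.
\]
Let $z_\eps$ be the point of the geodesic from $y$ to $x$ at distance $\eps\sfd(x,y)$ from $y$. For fixed $y\in B$, the measure contraction property says that $x\mapsto z_\eps$ pushes $\mm\restr B$ to a measure bounded by $C\eps^{-N}\mm\restr{B'}$. Thus we can fix $\delta=\delta(n,N)$ so that $\theta(z_\eps)\ge\delta\eps^\kappa$ for all $x\in B$ outside a set of measure $1/8$. By \eqref{eq:quarter} and \eqref{eq:Tt}, for every $y\in B$ the conditions
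\begin{equation}\label{eq:two}
\theta(z)\ge c,\qquad\theta(z_\eps)\ge\delta\eps^\kappa
\end{equation}
hold on a set of points $x\in B$ of measure at least $1/8$.

Now fix $x$ and use the rays from $x$, so that $y=\gamma_\alpha(t)$ and $z_\eps=\gamma_\alpha((1-\eps)t)$. If $s\ge\eps t$, Lemma \ref{le:1d} i) gives $\theta(z_\eps)\le C_0\theta(y)$ with $C_0=C_0(n,N)$. Define $\eps$ by $\delta\eps^\kappa=C_0\lambda$. We may assume that $\lambda$ is so small that $\eps\le1/2$.

If $\theta(y)<\lambda$ and \eqref{eq:two} holds, we must then have $s<\eps t<\eps T$. In particular $t>T/2$, and $\theta_\alpha(T/2)\ge c$ by \eqref{eq:mid}. The reflected \eqref{eq:low} with $q=2$ gives
\[
h_\alpha(t)\le C\lambda^2(T/s)^\kappa h_\alpha(T/2).
\]
Integrate over $s<\eps T$, then in $\alpha$ using \eqref{eq:mass}, and finally over $x\in B$. The result is
\[
\tfrac18\mm(B\cap\{\theta<\lambda\})\le C\lambda^2\eps^{1-\kappa}\le C\lambda^{1+1/\kappa}.\qedhere
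\]
\end{proof}

\begin{corollary}\label{cor:charts}
Let $B$ be a ball of radius at most $1$, let $U\subset B$ be Borel and let $\varphi:U\to\R^n$ be $L$-biLipschitz onto its image, for instance the restriction to $B$ of a Mondino--Naber chart. Then $\varphi_*(\mm\restr U)=\rho\mathcal L^n$, where
\[
\|\rho\|_{L^\infty}\le CL^n\,\frac{\theta_B^2}{\Theta_B},\qquad\int_{\{\rho<\lambda\Theta_B\}}\rho\,\d\mathcal L^n\le C(L^n\lambda)^p\,\mm(B)\quad\forall\lambda>0 .
\]
\end{corollary}
\begin{proof}
Since $\varphi$ changes $\Hn$ by a factor between $L^{-n}$ and $L^n$, we have $L^{-n}\theta\le\rho\circ\varphi\le L^n\theta$ $\mm$-a.e.\ on $U$. Apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Covering numbers and Hausdorff measure}

Recall \eqref{eq:D}, and for $t\ge1$ define
\[
\Phi(t):=\begin{cases}t^n&\text{if }N<N_*,\\ t^n(1+\log t)&\text{if }N=N_*,\\ t^D&\text{if }N>N_*.\end{cases}
\]

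\begin{theorem}\label{thm:cov}
Let $X$ be as in Theorem \ref{thm:main} and let $0<r\le R\le1$. Every ball of radius $R$ can be covered by $C(n,N)\Phi(R/r)$ balls of radius $r$. In particular $\dim_{\mathcal H}X\le\max\{n,D\}$.

If $N<N_*$, then $\Hn(B_R(x))\le CR^n$ and $\Hn=\theta^{-1}\mm$ as measures on $X$. If in addition $X$ is compact, the number of eigenvalues of $-\Delta$ not exceeding $\lambda$ is asymptotic to $(2\pi)^{-n}\omega_n\Hn(X)\lambda^{n/2}$ as $\lambda\to\infty$.
\end{theorem}

We argue by induction on $n$, with $N$ fixed. Spaces of essential dimension at most $1$ are points, intervals or circles \cite{KL}, and for them the covering bound holds with $\Phi(t)=t$. The function $\max\{n,D(n,N)\}$ is strictly increasing in $n$, so we can fix $d$ with
\[
\max\{n-1,D(n-1,N)\}<d<\max\{n,D(n,N)\}.
\]
By the inductive hypothesis there is $\varrho=\varrho(n,N)\le1/4$ with the following property. In any $\RCD(-1,N)$ space of essential dimension less than $n$, every closed unit ball is covered by at most $\varrho^{-d}$ balls of radius $\varrho/2$.

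We say that a ball $B$ is \emph{$\Lambda$-thick} if $\mm(B\cap\{\theta\le\Lambda\Theta_B\})\ge\mm(B)/\Lambda$. The next lemma is a quantitative form of the argument in \cite{GP}, where gradient fields are pushed forward by a chart.

\begin{lemma}\label{le:dich}
There is $\Lambda=\Lambda(n,N)$ such that every ball of radius $r\le1$ in $X$ is either $\Lambda$-thick or covered by at most $\varrho^{-d}$ balls of radius $\varrho r$.
\end{lemma}
\begin{proof}
Otherwise there are normalised balls $B^i$, in spaces $(X_i,\sfd_i,\mm_i)$ of essential dimension $n$, which are not $i$-thick and have no such covering. Along a subsequence, the spaces pointed at the centres converge in the measured Gromov--Hausdorff sense to an $\RCD(-1,N)$ space $X_\infty$ \cite{GMS}. We realise the convergence in a common metric space. By the choice of $\varrho$, the essential dimension of $X_\infty$ is at least $n$.

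Hence there are $t>0$ and Lipschitz functions $f_1,\dots,f_n$ with bounded support in the common space such that the gradients of $P_tf_1,\dots,P_tf_n$, computed in $X_\infty$, are independent on a subset of positive measure of its unit ball. On $X_i$ put $u_a:=P_tf_a$, $u:=(u_1,\dots,u_n)$ and $A:=(\la\nabla u_a,\nabla u_b\ra)_{a,b}$.

The Lipschitz constants of the $u_a$ and the $L^2$ norms of $\nabla u_a$, $\Delta u_a$, $\Hess u_a$ are bounded in $i$. In the rest of the proof, constants may depend on these bounds but not on $i$. By \cite{GMS,AH} the $u_a$ converge strongly in $W^{1,2}$, and the uniformly bounded matrices $A$ converge strongly in $L^1$. So we can find a Lipschitz function $\phi$ supported in $B^i$ and a smooth function $\Psi$ with compact support in the invertible matrices, both with values in $[0,1]$ and independent of $i$, such that
\[
\int\phi\Psi(A)\,\d\mm_i\ge\delta>0\qquad\text{for all large }i.
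\]

Let $\nu:=u_*(\phi\Psi(A)\mm_i)$. For $g\in C_c^\infty(\R^n)$ the chain rule gives
\[
\int\partial_ag\,\d\nu=-\int g\circ u\ \dv\Big(\phi\Psi(A)\sum_b(A^{-1})_{ab}\nabla u_b\Big)\d\mm_i\le C\|g\|_\infty .
\]
Thus $\nu$ has a $BV$ density, and the Sobolev inequality gives $\nu(F)\le C\mathcal L^n(F)^{1/n}$ for measurable $F$. The set $E:=B^i\cap\mathcal R^*\cap\{\theta>i\}$ has $\Hn(E)\le1/i$, so
\[
\int_E\phi\Psi(A)\,\d\mm_i\le\nu(u(E))\le Ci^{-1/n}.
\]
For large $i$ this forces $\mm_i(B^i\cap\{\theta\le i\})\ge\delta/2$. So $B^i$ is $i$-thick, a contradiction.
\end{proof}

From now on, thick means $\Lambda$-thick with this value of $\Lambda$.

\begin{lemma}\label{le:count}
Let $B=B_1(\bar x)$ be normalised and $r\le1/2$. If $x_1,\dots,x_M\in B_{1/2}(\bar x)$ are $r$-separated and all the balls $B_i:=B_r(x_i)$ are thick, then $M\le C\Phi(1/r)$.
\end{lemma}
\begin{proof}
Let $G_i:=B_i\cap\{\theta\le\Lambda\Theta_{B_i}\}$. For $\eps\in(0,1/2)$ let $\mathcal G\subset B\times B$ be the set of pairs $(x,y)$ with $\theta(z)\ge\theta_B/\Lambda_0$ and $s\ge\eps rT$.

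Fix $x$. If a ray from $x$ contains a point of $B_i$ with $s<\eps rT$, then its whole final part $\{0<s<rT\}$ lies in $B_{5r}(x_i)$. By Lemma \ref{le:1d} i), the part $\{0<s<\eps rT\}$ carries at most $C\eps$ times the mass of this final part. Hence $\mm(\{y\in B_i:s<\eps rT\})\le C\eps\,\mm(B_i)$. Using \eqref{eq:quarter} with $y$ fixed, we can choose $\eps=\eps(n,N)$ so that
\[
(\mm\otimes\mm)\big(\mathcal G\cap(B\times G_i)\big)\ge\tfrac14\mm(G_i)-C\eps\,\mm(B_i)\ge c\,\mm(B_i).
\]
On $G_i$ we have $1/\theta\ge cr^n/\mm(B_i)$, and the balls $B_i$ have bounded overlap. Therefore
\[
Mr^n\le C\int_{\mathcal G}\frac1{\theta(y)}\,\d\mm(x)\,\d\mm(y).
\]

We estimate the integral in $y$ for fixed $x$. On $\mathcal G$ we have $\theta(z)\ge c$, by \eqref{eq:Tt}. By \eqref{eq:mid}, the points with $t\le T/2$ contribute at most $C$. For the others, \eqref{eq:mid} and the reflected \eqref{eq:low} with $q=1$ give
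\[
h_\alpha(t)/\theta_\alpha(t)\le C(T/s)^{D-n+1}h_\alpha(T/2).
\]
By \eqref{eq:mass} we conclude that $Mr^n\le C\int_{\eps r}^1\sigma^{n-1-D}\,\d\sigma\le Cr^n\Phi(1/r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
Let $B=B_1(\bar x)$ be normalised and $E\subset B_{1/4}(\bar x)$. For $j\ge1$ let $M_j$ be the least number of balls of radius $\varrho^j$ needed to cover $E$. Let $Y_j$ be the largest size of a $\varrho^j$-separated set of centres of thick balls of radius $\varrho^j$ which meet $E$.

\smallskip\noindent{\bf Step 1: The covering bound.} Take an optimal covering of $E$ at scale $\varrho^j$. By Lemma \ref{le:dich}, each of its balls that is not thick is covered by $\varrho^{-d}$ balls of radius $\varrho^{j+1}$. The thick ones lie in a union of $Y_j$ balls of radius $2\varrho^j$, which is covered by $CY_j$ balls of radius $\varrho^{j+1}$. So $M_{j+1}\le\varrho^{-d}M_j+CY_j$. Since $M_1\le C$,
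\begin{equation}\label{eq:rec}
M_k\le C\varrho^{-kd}+C\sum_{j=1}^{k-1}\varrho^{-(k-j)d}\,Y_j .
\end{equation}
Lemma \ref{le:count} gives $Y_j\le C\Phi(\varrho^{-j})$, and $d<\max\{n,D\}$, so $M_k\le C\Phi(\varrho^{-k})$. By scaling and doubling this is the covering bound, and the induction is complete. The bounds on $\dim_{\mathcal H}X$ and on $\Hn(B_R(x))$ follow at once.

\smallskip\noindent{\bf Step 2: Equi-integrability.} Assume $N<N_*$, so that $d<n$ and $p>1$. By \eqref{eq:mainlow}, the function $\omega(\tau):=\int_{B\cap\{\theta\le\tau\}}\theta^{-1}\,\d\mm$ is bounded and tends to $0$ as $\tau\downarrow0$. Put $g_r(x):=r^n/\mm(B_r(x))$. Let $r=\varrho^k$ and $L>0$, and apply \eqref{eq:rec} to $E:=B_{1/4}(\bar x)\cap\{g_r>L\}$.

If $B'$ is a thick ball of radius $\varrho^j\ge r$ which meets $E$, then $\Theta_{B'}\le C\varrho^{-(k-j)\kappa}/L$ by Bishop--Gromov. By thickness, the integral of $1/\theta$ over $B'\cap\{\theta\le\Lambda\Theta_{B'}\}$ is at least $\varrho^{jn}/\Lambda^2$. Bounded overlap then gives $\varrho^{jn}Y_j\le C\omega(C\varrho^{-(k-j)\kappa}/L)$. The integral of $g_r$ over any ball of radius $r$ is at most $Cr^n$, so
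\[
\int_Eg_r\,\d\mm\le Cr^nM_k\le Cr^{n-d}+C\sum_{i\ge1}\varrho^{i(n-d)}\omega\big(C\varrho^{-i\kappa}/L\big).
\]
The series tends to $0$ as $L\to\infty$. Moreover $g_{r'}\approx g_r$ for $\varrho r\le r'\le r$. Since $g_r\to(\omega_n\theta)^{-1}$ a.e.\ as $r\downarrow0$, we conclude that this convergence holds in $L^1_{loc}(\mm)$.

\smallskip\noindent{\bf Conclusion.} Let $S$ be a compact $\mm$-null set. A maximal $r$-separated subset of $S$ has at most $Cr^{-n}\int_{\{\sfd(\cdot,S)<r\}}g_r\,\d\mm=o(r^{-n})$ points, so $\Hn(S)=0$. As $\Hn$ is a Radon measure, inner regularity gives $\Hn(X\setminus\mathcal R^*)=0$, that is, $\Hn=\theta^{-1}\mm$.

Finally, by Ambrosio--Honda--Tewodrose \cite{AHT}, on a compact space the condition $\lim_r\int g_r\,\d\mm=\int\lim_rg_r\,\d\mm<\infty$ implies Weyl's law with constant $(2\pi)^{-n}\omega_n\Hn(\mathcal R^*)$. This condition was verified in Step 2.
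\end{proof}

\subsection{Optimality}\label{se:sharp}

\begin{proposition}\label{prop:sharp}
Let $2\le n<N<\infty$, with $n$ an integer.
\begin{itemize}
\item[i)] There is an $\RCD(0,N)$ space of essential dimension $n$ with a ball $B$ such that $\mm(B\cap\{\theta<\lambda\})\approx\lambda^p$ for small $\lambda$.
\item[ii)] If $N\ge N_*$, there is an $\RCD(0,N)$ space of essential dimension $n$ in which some $\mm$-null set has positive $\mathcal H^D$ measure, and some unit ball $B$ satisfies $\Hn(B\cap\mathcal R^*)=\infty$ and needs at least $c\,\Phi(1/r)$ balls of radius $r$ to be covered.
\end{itemize}
\end{proposition}
\begin{proof}
For $a\ge0$ and $b>0$, equip $(0,\infty)\times\R^{n-1}$ with the metric $\d t^2+t^{-2a}|\d v|^2$ and the measure $\mm:=t^b\,{\rm vol}=t^{b-(n-1)a}\,\d t\,\d v$. Let $X$ be the completion, so that $\theta=t^b$. The eigenvalues of the $N$-Bakry--\'Emery Ricci tensor, multiplied by $t^2$, are
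\begin{equation}\label{eq:BE}
b-\frac{b^2}\kappa-(n-1)a(a+1)\qquad\text{and}\qquad a\big(b-1-(n-1)a\big).
\end{equation}
Suppose that both are non-negative. The retraction $(t,v)\mapsto(\max\{t,\eps\},v)$ is $1$-Lipschitz, so $\{t\ge\eps\}$ is a convex subset of $X$. It is a smooth weighted manifold with convex boundary, hence an $\RCD(0,N)$ space \cite{Han20}. Letting $\eps\downarrow0$, stability \cite{GMS} shows that $X$ is $\RCD(0,N)$.

The maps $(t,v)\mapsto(\mu t,\mu^{1+a}v)$ multiply distances by $\mu$. So the distance on the null set $\{t=0\}$ is a multiple of $|v-v'|^{1/(1+a)}$, and this set has positive $\mathcal H^{(n-1)(1+a)}$ measure. If $B$ is a unit ball centred on it, then for small $\lambda$
\[
\mm(B\cap\{\theta<\lambda\})\approx\lambda^{(b+1-(n-1)a)/b}.
\]

For i) with $\kappa\le1$, take $a=0$ and $b=\kappa$. For $\kappa\ge1$ we have $2/(n+1)<p_0\le2$, and we take
\[
a=\frac{2-p_0}{(n+1)p_0-2},\qquad b=\frac{2n}{(n+1)p_0-2}.
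\]
The first expression in \eqref{eq:BE} vanishes by \eqref{eq:p0}. Moreover
\[
b-(n-1)a=\frac{(n-1)p_0+2}{(n+1)p_0-2}\ge1,\qquad b+1-(n-1)a=p_0b.
\]
So the second expression is non-negative and the exponent is $p_0$.

For ii), take $b=\kappa/2$ and $(n-1)a=D-n+1\ge1$. Then $(n-1)a(a+1)=\kappa/4$, so the first expression vanishes. Also $b\ge2(n-1)a\ge1+(n-1)a$, so the second is non-negative. We have $(n-1)(1+a)=D$. For small $r$, the volume of $B\cap\{t\ge2r\}$ is comparable to $\int_r^1t^{n-1-D}\,\d t\approx r^n\Phi(1/r)$, which is unbounded. Since balls of radius $r$ meet this region in volume at most $Cr^n$, the remaining claims follow.
\end{proof}

\end{document}
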